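# Bounded clique-width is undecidable for finitely defined graph classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an integer $p$ for which no algorithm decides, given graphs $H_1,\dots,H_p$, whether the $(H_1,\dots,H_p)$-free graphs have bounded clique-width. This contrasts with treewidth, for which a simple criterion is known. The same construction gives a pattern-free class of unbounded rank-width, answering a question of Duron, Mählmann and Toruńczyk.

## 1. Introduction

A graph is *$\mathcal F$-free* if it has no induced subgraph isomorphic to a member of $\mathcal F$. Dabrowski, Huang and Paulusma [7] ask: *what kinds of properties of a graph class ensure that its clique-width is bounded?* Their paper is part of a long programme that approaches this question by classifying the classes of $(H_1,\dots,H_p)$-free graphs.

**Previous results.**

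- For $p=1$, clique-width is bounded exactly when $H_1$ is an induced subgraph of $P_4$ [9].
- For $p=2$, the papers [7, 9] left thirteen cases open up to equivalence. Later work reduced this to five [8].
- All sets of forbidden four-vertex graphs are classified [1].
- For treewidth the programme is complete. Lozin and Razgon [16] proved that a finite set $\mathcal F$ gives bounded treewidth exactly when it contains a complete graph, a complete bipartite graph, a forest with at most three leaves per component, and the line graph of such a forest.
- Duron, Mählmann and Toruńczyk [11] proved that hereditary 2-well-quasi-ordered classes have bounded clique-width. Such classes are *pattern-free* (see Section 7), and they asked whether pattern-freeness alone suffices. Brignall [3] showed that pattern-freeness is the strictly weaker condition.

There are uncountably many minimal hereditary classes of unbounded clique-width [4], and many classes of unbounded clique-width have undecidable monadic theories [10]. Neither fact rules out an effective classification of the finitely defined classes. We show that none exists.

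**Theorem 1.** *There is an integer $p$ such that the following problem is $\Sigma_1$-complete, and hence undecidable: given graphs $H_1,\dots,H_p$, do the $(H_1,\dots,H_p)$-free graphs have bounded clique-width?*

To my knowledge, undecidability was not known even when $p$ is part of the input.

**Corollary 2.** *For this $p$, no computable function of $\max_i|V(H_i)|$ bounds the clique-width of all those classes of $(H_1,\dots,H_p)$-free graphs whose clique-width is bounded.*

**Theorem 3.** *There is a hereditary pattern-free class of unbounded clique-width.*

Since $\mathrm{rw}\le\mathrm{cw}\le 2^{\mathrm{rw}+1}-1$ [18], all three statements also hold for rank-width. Our $p$ is very large and we do not compute it. We do not settle the five remaining cases with $p=2$.

**The idea.** Forbidding induced subgraphs cannot force a vertex to be present. If a computation is written on the vertices of a grid, one can delete most of it and still keep a large subdivided wall. We therefore store the computation in the internal nodes of cotrees, which are not vertices of the graph. The main step, in Section 5, shows that large clique-width forces a large complete piece of the computation to survive.

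Our tiles use Kari's arithmetic method [15]. The layered intervals are in the spirit of layered wheels [21] and the chord diagrams of [13]. Braunfeld [2] earlier used tilings to prove that joint embedding is undecidable for hereditary classes.

**Tools.** Besides the theorems of Ramsey, Menger, Higman and Kruskal, we use the following.

- **(T1)** A Turing machine is *immortal* if it runs forever from some state and some infinite tape, and *mortal* otherwise. Mortality is $\Sigma_1$-complete [14].
- **(T2)** Bounded treewidth implies bounded clique-width. Monadic second-order (MSO) transductions, which may use arbitrary vertex labels, preserve bounded clique-width [5].
- **(T3)** Graphs excluding a fixed grid minor have bounded treewidth [20].
- **(T4)** Graphs of bounded clique-width with no $K_{4,4}$ subgraph have bounded treewidth [12].

A rooted tree whose internal vertices carry bits defines a *cograph* on its leaves: two leaves are adjacent if their least common ancestor (lca) carries 1. Cographs are exactly the $P_4$-free graphs. Suppressing vertices with one child and contracting edges between equal bits produces the unique *cotree* of the cograph.

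## 2. A tiling problem

Let $T_k$ be the Turing machine described by the binary expansion of $k\ge2$. An invalid description denotes a machine that halts at once.

Given a finite set $\Sigma$ of *tiles* and $\mathcal R\subseteq\Sigma^{10}$, a *tiling* is a map $\tau:\mathbb N\times\mathbb Z\to\Sigma$ such that, for all $n,j$,
$$\big(\tau(n,j),\ \tau(n,j+1),\ \tau(n+1,8j),\dots,\tau(n+1,8j+7)\big)\in\mathcal R. \tag{1}$$
A *quarter tiling* is such a map on $\mathbb N\times\mathbb N$. Each of our tiles will carry a bit, and $\mathcal R$ will force all tiles in row $n$ to carry the same bit $\beta_n$. Call $\tau$ *$e$-alternating* if $\beta_{n+e}\ne\beta_n$ for all $n$.

**Lemma 4.** *There are fixed $\Sigma$ and $\mathcal R$ such that the following hold for every $k\ge 2$ and every prime $e$ with $2^k\le e<2^{k+1}$.*

1. *If $T_k$ is immortal, there is an $e$-alternating tiling.*
2. *If there is an $e$-alternating quarter tiling, then $T_k$ is immortal.*

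**Proof.** *Step 1: a fixed stack machine.* Consider machines with a finite control and finitely many infinite binary stacks. A transition reads one input bit and changes the state. On each stack it does nothing, pushes a specified bit, or pops a specified bit. A pop is legal only if that bit is on top. A *run* is an infinite legal sequence of transitions from any state and any stack contents. Larger stack alphabets are simulated in real time by parallel stacks.

Call a maximal constant segment of the input a *block*. Our machine $U$ remembers the previous input bit and runs two processes on separate stacks.

The first process records the length of each block in unary above a fresh marker and compares it with the length of the next block. It uses two stacks alternately. It stops $U$ if the lengths differ or equal 1.

The second process works in rounds, each lasting a fixed number of blocks. It begins a round by putting fresh markers on its work stacks. It measures the length $b$ of the first block and computes $k'=\lfloor\log_2b\rfloor$. It then performs one step of $T_{k'}$ on a configuration stored in three further stacks, which hold the state and the two halves of the tape. It stops $U$ if it reads an invalid code, if $T_{k'}$ halts, or if the round ends before this work is done. The work takes $O(b)$ steps, so we can fix the number of blocks per round to be sufficient whenever all blocks have length $b$.

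If $T_k$ is immortal, then $U$ has a run on $0^e1^e0^e1^e\cdots$. Conversely, take a run whose input satisfies $\beta_{n+e}\ne\beta_n$ for all $n$. There are infinitely many blocks, so eventually they all have the same length $b\ge2$. Shifting by $e$ preserves block boundaries, so $b$ divides $e$, and thus $b=e$. From some round on, $U$ simulates infinitely many consecutive steps of $T_k$. Hence $T_k$ is immortal.

*Step 2: affine maps.* Represent pushing $s$ by $x\mapsto(x+2s)/3$, and popping $s$ by $x\mapsto3x-2s$. If $U$ has $\nu$ stacks, each transition $t$ gives an affine map $x\mapsto A_tx+b_t$ of $\mathbb R^\nu$.

A sequence of transitions with matching states is a run exactly when these maps have an orbit in $[0,1]^\nu$. For one direction, encode a stack $s_1s_2\cdots$ as $\sum2s_i3^{-i}$. For the other, match pushes with pops as brackets. By induction on nesting, the segment from a push of $s$ to its matching pop of $s'$ adds $2(s-s')$ to the coordinate, which forces $s=s'$. The unmatched pops specify the initial stack.

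*Step 3: tiles, following [15].* A tile is a triple $(t,u,\gamma)$, where $t$ is a transition, $u\in\{0,1\}^\nu$, and $\gamma\in(\frac1{24}\mathbb Z\cap[-3,1])^\nu$. Its bit is the input bit of $t$. The relation $\mathcal R$ requires that the first two tiles have the same transition $t$, that the other eight have a common transition starting in the state where $t$ ends, and that
$$A_tu(n,j)+b_t-\tfrac18\sum_{i=0}^7u(n+1,8j+i)=\gamma(n,j+1)-\gamma(n,j). \tag{2}$$

Given an orbit $(x_n)$ for transitions $(t_n)$, we satisfy (2) by setting, coordinatewise,
$$u(n,j)=\lfloor(j+1)x_n\rfloor-\lfloor jx_n\rfloor,\qquad \gamma(n,j)=A_{t_n}\lfloor jx_n\rfloor+jb_{t_n}-\tfrac18\lfloor8jx_{n+1}\rfloor .$$
Conversely, given a quarter tiling, let $x_n^L$ be the average of $u(n,j)$ over $0\le j<8^nL$. Summing (2) gives $x^L_{n+1}=A_{t_n}x_n^L+b_{t_n}+O(1/L)$. A subsequential limit as $L\to\infty$ is an orbit in $[0,1]^\nu$. ∎

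## 3. The construction

### 3.1 Coloured chords

For $n\in\mathbb N$ and $j\in\mathbb Z$, the *chord* $I(n,j)$ is the open interval with centre $j8^{-n}$ and radius $\frac348^{-n}$. It has *level* $n$ and *index* $j$. Write $I\to J$ if
$$\inf I<\inf J<\sup I<\sup J,$$
and say in this case that $I$ and $J$ *cross*.

No real number is an endpoint of two chords. An endpoint of a chord of level $n$ lies in exactly one chord of each level $n'>n$. That chord is centred at the endpoint and has even index. So if two chords cross, either they are consecutive on one level, or the smaller is centred at an endpoint of the larger. In particular, a chord crosses at most three chords at least as large as itself, and therefore
$$\text{the crossing graph of the chords has no }K_{4,4}\text{ subgraph.} \tag{3}$$

Put $hI(n,j)=I(n,j+1)$ and $dI(n,j)=I(n+1,8j+6)$. Thus $dI$ is the largest chord centred at the right end of $I$, and $dh=h^8d$.

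Given a tiling $\tau$, assign to $I=I(n,j)$ the tile $\tau(I)=\tau(n,j-o_n)$, where $o_0=0$ and $o_{n+1}=8o_n+6$. Then (1) becomes
$$\big(\tau(I),\tau(hI),\tau(dI),\tau(hdI),\dots,\tau(h^7dI)\big)\in\mathcal R. \tag{4}$$

Fix $q>|\Sigma|$ coprime to 3, and regard $\Sigma$ as a subset of $\mathbb Z_q\setminus\{0\}$. The *colours* are the elements of $C=\mathbb Z_9\times\mathbb Z_q$. This group is cyclic of order $m=9q$ and is generated by $\mathbf 1=(1,1)$. The two coordinates of a colour are its *tag* and its *symbol*. A colour is *blank* if its symbol is 0.

A *model* consists of a tiling $\tau$ and a colouring $c$ of the chords satisfying these rules.

- The chord $dI$ is blank and has tag $\operatorname{tag}(I)+2$.
- Every other chord centred at an endpoint of $I$ has colour $c(I)+\mathbf 1$.
- Chords of odd index are not blank, and $hdI$ has symbol $\tau(I)$.
- For every $I$, we have $\operatorname{tag}(hI)-\operatorname{tag}(I)\in\{3,\dots,7\}$.

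Every tiling extends to a model. Colour level by level, treating even indices first. The last rule then asks that the tag at an odd index lie in two five-element subsets of $\mathbb Z_9$, and any two such subsets intersect.

A *system* is a finite linearly ordered set $X$ with colours $c(x)\in C$ and a symmetric bit $E(x,y)$ for each pair of distinct elements of the same colour. Write $xy|z$ if
$$E(x,z)=E(y,z)\ne E(x,y).$$
In any rooted tree representing $E$, this implies that $z$ is not below the lca of $x$ and $y$.

A system *comes from* a model if its elements are real numbers that are not endpoints of chords, and $E(x,y)$ is the parity of the number of chords of colour $c(x)$ containing both $x$ and $y$. The colours of the elements are arbitrary.

**Lemma 5.** *The following hold in every model.*

**(G1)** *If $I\to J$, exactly one of the following holds, and the tag difference determines which:*

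- *$J=hI$;*
- *$J=dI$;*
- *$J\subsetneq dI$ is centred at the right end of $I$, and $c(J)=c(I)+\mathbf 1$;*
- *$I$ is centred at the left end of $J$, and $c(I)=c(J)+\mathbf 1$.*

*In particular, chords of equal colour do not cross, and blank chords cross only as $I\to dI$.*

**(G2)** *We have $dI\subset hI$ and $d^2I\subset hI\setminus I$. For $J\in\{hI,dI\}$, chords centred at the left end of $I$ miss $J$, and chords centred at the left end of $J$ lie inside $I$.*

**(G3)** *Let $J\in\{hI,dI\}$. If $z\in I\setminus J$, $y\in I\cap J$ and $y'\in J\setminus I$ all have colour $c(J)$, then $yy'|z$.*

**(G4)** *The chords $dI$ and $d^{10}I$ have the same colour and are properly contained in the same blank chords.*

**(G5)** *If $x<x'<y<y'$ have one colour, then $E(x,y)+E(x,y')+E(x',y)+E(x',y')$ has the parity of the number of chords of that colour with left end in $(x,x')$ and right end in $(y,y')$.*

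**Proof.** (G1) follows from the description of crossings and the colouring rules. (G5) is inclusion–exclusion. For (G2), rescale so that $I=(-\frac34,\frac34)$. Then $hI=(\frac14,\frac74)$ and $dI=(\frac{21}{32},\frac{27}{32})$, and the next two levels after that of $I$ have radii $\frac3{32}$ and $\frac3{256}$.

For (G3), consider chords of colour $c(J)$. One containing $y$ and $y'$ but not $z$ crosses $I$, so it equals $J$ by (G1). One containing $z$ and $y$ must contain $J$, and hence $y'$.

For (G4), the tags differ by 18, so the colours agree. Let $dI$ have level $n$, and rescale it to $(-\frac34,\frac34)$. Then $d^{s+1}I$ has centre $\frac67(1-8^{-s})$. For $0\le s\le8$, the only chord of level $n+s$ containing $d^{10}I$ is $hd^{s+1}I$, which is not blank. The only endpoint in $[-\frac34,\frac67]$ of a chord of level below $n$ is $0$. It belongs to $I$, which contains neither of our two chords. Every other chord of level below $n$ contains both or neither. ∎

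### 3.2 From systems to graphs

Fix a linear order on $C$ and put $\rho=2m+6$. Vertices will have *types* $O_c$ and $K_c$ for $c\in C$, and $M_1,\dots,M_\rho$. Give each type a distinct *code*:

- $M_1$ has code $\emptyset$;
- $M_i$ has code $\{i\}$ for $2\le i\le\rho-1$;
- the remaining types have distinct two-element subsets of $\{3,\dots,\rho-2\}$.

For a system $X$, build the typed graph $G(X)$ as follows.

1. For each $x\in X$, take a path whose vertices have types $O_{c(x)},M_1,\dots,M_\rho,K_{c(x)}$. This is the *thread* of $x$, and its interior vertices are *markers*.
2. Join the $O$-ends of $x$ and $y$ if $x<y$ and $c(x)$ strictly precedes $c(y)$.
3. Join the $K$-ends of $x$ and $y$ if $c(x)=c(y)$ and $E(x,y)=1$.
4. For $2\le i\le\rho-1$, join each vertex of type $M_i$ to every other vertex whose code contains $i$.

A typed graph is *honest* if it is an induced subgraph of $G(X)$ for a system $X$ coming from some model. By (G1), each type $K_c$ then induces a cograph.

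Let $N=2(2m+\rho)^\rho+1$, and let $\Pi$ be the typed graph induced by the markers of $N$ threads.

**Lemma 6.** *Let $H$ be $\Pi$, or $G(X)$ for any system with $|X|\ge N$. Every induced embedding of the underlying graph of $H$ into an honest graph preserves types.*

**Proof.** View a copy of $\Pi$ in $H$ as $N$ rows and $\rho$ columns. Three rows receive the same sequence of types. Restrict attention to these rows.

Two consecutive columns are joined by a perfect matching, and their six vertices contain an induced $P_4$. In an honest graph, adjacency between two types, possibly equal, is constant except in three cases:

- two different $O$-types, where neighbourhoods are nested;
- a single $K$-type, which is $P_4$-free;
- two types consecutive on a thread.

So each of the three rows maps into a thread. Its interior columns are triangles, so they cannot receive the independent types $M_1$ or $M_\rho$. Each row therefore receives the types $M_1,\dots,M_\rho$, in order or reversed. Reversal is impossible, because $M_\rho$ has neighbours among $M_3,\dots,M_{\rho-2}$ and $M_1$ does not.

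In both graphs, any other vertex is adjacent to at least two of the three chosen $M_i$-vertices exactly when $i$ belongs to its code. So its type is preserved too. ∎

Call a typed graph *locally honest* if all its induced subgraphs with at most $\kappa_0=1000m(\rho+2)$ vertices are honest.

**Lemma 7.** *There is a finite set $\mathcal F_0$ of graphs such that every honest graph is $\mathcal F_0$-free, and every $\mathcal F_0$-free graph can be given types that make it locally honest.*

**Proof.** Let $\mathcal E$ be the hereditary class of $\Pi$-free underlying graphs of honest graphs. We first show that $\mathcal E$ is well-quasi-ordered by induced embeddings, even when each vertex carries an extra bit.

A member has fewer than $N$ threads with all markers present. Delete one marker from each of these threads. Record at every remaining vertex its type, its extra bit and its adjacency to the deleted vertices. No piece of a thread now joins an $O$-vertex to a $K$-vertex. So the graph is described, over finite alphabets, by:

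- a word listing the $O$-vertices in order, with their pendant pieces;
- a leaf-labelled cotree for the $K$-vertices, with their pendant pieces;
- a multiset of the other pieces, and bounded data on the deleted vertices.

Higman's and Kruskal's theorems now give the claim.

It follows, by an argument of Pouzet [19], that $\mathcal E$ has finitely many minimal forbidden graphs. Indeed, delete one vertex from each and mark its neighbours. The resulting marked members of $\mathcal E$ form an antichain.

Choose $\kappa\ge\kappa_0+|V(\Pi)|$ larger than the order of all these graphs. Let $\mathcal F_0$ consist of the graphs on at most $\kappa$ vertices that do not underlie an honest graph. Let $G$ be $\mathcal F_0$-free. If $G$ is $\Pi$-free, then $G\in\mathcal E$ and we are done. Otherwise fix a copy of $\Pi$. Every set of at most $\kappa$ vertices containing this copy has an honest typing. By Lemma 6 and the last paragraph of its proof, these typings all agree. ∎

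The set $\mathcal F_0$ is fixed once and for all, so our reduction does not need to compute it.

## 4. Locally honest graphs

Let $G$ be locally honest. Its edges are the code edges of rule 4, edges forming disjoint subpaths of threads, edges between $O$-vertices of different colours, and a cograph on each type $K_c$.

A *point* is a complete thread. We identify a point with either of its ends. A *node* of colour $c$ is an internal vertex, other than the root, of the cotree of $K_c$. We identify a node with its set of leaves, which need not all be points.

For $O$-vertices of different colours, rule 2 lets us read a relation $x<y$ from adjacency. This relation is acyclic: a shortest directed cycle in an orientation of a complete multipartite graph has length at most four, and local honesty excludes such cycles.

**Lemma 8 (realization).** *Choose at most 100 nodes and at most $500m$ points or $O$-vertices. There are a model, reals $\hat x$ for the chosen points and $O$-vertices, and distinct chords $\hat A$ for the chosen nodes, such that:*

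1. *colours, the bits $E$, and comparisons between different colours are preserved;*
2. *within one colour, $x\in A$ exactly when $\hat x\in\hat A$, and both inclusion and disjointness hold for nodes exactly when they hold for the corresponding chords.*

**Proof.** For each chosen node $A$, add two leaves whose lca is $A$, and a leaf in the parent of $A$ but not in $A$. Together with the chosen threads and $O$-vertices, these form a set $W$ that induces an honest graph. This supplies the model and the reals.

The added leaves ensure that the sets $A\cap W$ are distinct nodes of the cotrees of $G[W]$. Those cotrees are also obtained by reducing the inclusion trees of the chords of each colour. So $A\cap W$ is the trace of some chord $\hat A$ of the same colour. Equally coloured nodes, like equally coloured chords, are nested or disjoint, and the traces determine which. ∎

**Lemma 9.** *The relation $<$ extends to a linear order of the $O$-vertices in which the points of each node are consecutive among the points of its colour.*

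**Proof.** Take any linear extension and number its maximal monochromatic runs. Let $A$ and $B$ be siblings in a cotree, possibly leaves, that contain points.

Suppose a point of $A$ lies in an earlier run than a point of $B$, and a point of $B$ lies in an earlier run than a point of $A$. Realize these four points together with separating $O$-vertices of other colours. Both comparisons are preserved. This is impossible, because $A$ and $B$ are represented by disjoint intervals or single reals.

So the children of each cotree vertex can be ordered so that run numbers never decrease along the resulting order of the points. Permute each run to agree with this order. ∎

Fix such an order. From now on an *interval* of $G$ is a nonempty set of consecutive points.

For a node $A$ containing points, let $\ell(A)$ and $r(A)$ be its first and last points, and put $[A]=[\ell(A),r(A)]$. Let $A^-$ and $A^+$ be the points of colour $c(A)$ immediately before and after $[A]$, if they exist. Whenever we realize $A$, we also realize these four points. Every realized point of $[A]$, of any colour, then lands in $\hat A$.

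Write $A\to B$ if
$$\ell(A)<B^-<\ell(B)<r(A)<A^+<r(B).$$
The two colours must then differ. The comparisons between different colours give $\hat A\to\hat B$ in every realization, with $A^+$ realized to the right of $\hat A$.

If $A\to B$ and $\operatorname{tag}(B)-\operatorname{tag}(A)\in\{3,\dots,7\}$, write $B=hA$. If $A\to B$ and this difference is 2, write $B=dA$. By (G1), these nodes are unique when they exist, and they are realized by $h\hat A$ and $d\hat A$. From (G1) we also get:

**(C)** *Let $B\ne B'$ have the same colour. If $A\to B$ and $A\to B'$, or if $B\to A$ and $B'\to A$, then $c(B)=c(A)+\mathbf 1$.*

### Ladders and defect

A node $A$ *covers* an interval $[a,b]$ if $\ell(A)<a\le b<r(A)$. A *ladder* of length $t$ is a sequence $A_1,\dots,A_t$ of nodes of one colour in which each $A_i$ covers $[A_{i+1}]$.

Let $\lambda_c(Y)$ be the maximum length of a ladder of colour $c$ whose nodes all cover $Y$. Put $\lambda(Y)=\sum_c\lambda_c(Y)$, and write $\lambda(x)$ for $\lambda(\{x\})$. The *defect* of $Y$ is
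$$\Delta(Y)=\min_{x\in Y}\lambda(x)-\lambda(Y).$$

**Lemma 10.**

*(a) Extending $Y$ by one point decreases $\lambda(Y)$ by 0 or 1.*

*(b) Let $Y\subseteq Y'$. If $\lambda(Y)-\lambda(Y')>m(t-1)$, there is a ladder of length $t$ whose nodes all cover $Y$ and none covers $Y'$. Conversely, such a ladder implies $\lambda(Y)-\lambda(Y')\ge t-1$.*

*(c) If $Y\cap Z\ne\emptyset$, then $\lambda(Y\cup Z)\ge\min(\lambda(Y),\lambda(Z))-2m$.*

**Proof.** (a) Only the innermost node of a ladder can be lost, and only if it has the colour of the new point.

(b) For the first claim, some $\lambda_c$ drops by at least $t$. Take the innermost $t$ nodes of a longest ladder of that colour covering $Y$. For the converse, equally coloured nodes covering $Y$ are nested. So all but the outermost of the $t$ given nodes can be appended to a longest ladder of that colour covering $Y'$.

(c) We may assume $Y=[a,b]$ and $Z=[a',b']$ with $a\le a'\le b\le b'$. If the claim fails, (b) gives ladders $A_1,A_2,A_3$ covering $Y$ and $B_1,B_2,B_3$ covering $Z$, with no node covering $Y\cup Z$. Thus $r(A_1)\le b'$ and $\ell(B_1)\ge a$. It follows that $A_i\to B_j$ for $i,j\in\{2,3\}$. By (C), each of the two colours is the other plus $\mathbf 1$, which is impossible. ∎

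**Lemma 11.** *For each $D$, the locally honest graphs in which every interval has defect at most $D$ have bounded clique-width.*

**Proof.** Let $\Gamma$ be the union of the cotrees, the thread edges, and a path through all $O$-vertices in order. A fixed MSO transduction recovers $G$ from $\Gamma$. Its labels give the types, the cotree bits, the roots and the start of the path. By (T2) and (T3), it suffices to bound the grid minors of $\Gamma$.

Call an interval $[a,b]$ *balanced* if $\lambda(a),\lambda(b)\le\lambda(x)+1$ for all $x\in[a,b]$. The interval of all points is balanced. By Lemma 10(a), the values of $\lambda$ at consecutive points differ by at most 1. So if $[a,b]$ is balanced and $x$ minimizes $\lambda$ on its interior, then $[a,x]$ and $[x,b]$ are balanced.

We claim that at most $w=2+2m(D+3)$ vertices of $\Gamma$ separate the $O$-ends of the points of a balanced interval $[a,b]$ from those of the other points.

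In one cotree, take $t$ vertex-disjoint paths from points before $a$ to points strictly between $a$ and $b$. Their top vertices form a chain. By disjointness, the ends of each path lie strictly outside the hull of the next lower top. So all the tops except the highest form a ladder whose nodes cover $\{a\}$ but not $[a,b]$. Since $\lambda(a)-\lambda([a,b])\le D+1$, Lemma 10(b) gives $t\le D+3$. The same holds on the right. Apply Menger's theorem in each cotree, and also delete the $O$-ends of $a$ and $b$. This proves the claim.

Now suppose $\Gamma$ has a $2t\times2t$ grid minor with $t>2w$. Merge its $2\times2$ blocks to obtain a $t\times t$ grid minor in which every branch set contains a cycle. Every cycle of $\Gamma$ contains the $O$-end of a point. Choose one such point in each branch set.

By repeated splitting, some balanced interval contains more than $t^2/4$ and at most $t^2/2$ of the chosen points. Its separator meets at most $w$ rows and $w$ columns of the grid. The union of the other rows and columns is connected and contains all but $w^2<t^2/4$ of the chosen points. It therefore contains chosen points on both sides of the separator, a contradiction. ∎

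## 5. Large defect forces a complete patch

Consider a class of locally honest graphs with unbounded defects. Choose a minimal set $S\subseteq C$ such that intervals using only colours in $S$ have unbounded defect. Intervals using only a proper subset of $S$ then have bounded defect.

Take a sequence of graphs in the class, with intervals $\Omega=[a,b]$ using only colours in $S$, such that $R=\Delta(\Omega)\to\infty$. In this section all objects depend on the term of the sequence, and statements are meant for all sufficiently late terms. We write $f\gg g$ for $f-g\to\infty$.

Put $\mu(Y)=\lambda(Y)-\lambda(\Omega)$. Then $\mu(x)\ge R$ for every $x\in\Omega$. By the minimality of $S$,
$$\mu(Y)\ge R-O(1)\quad\text{whenever }Y\subseteq\Omega\text{ misses a colour of }S. \tag{5}$$

By Lemma 10(a), there is $x_0\in\Omega$ with $\mu([a,x_0])=2m+1$. Lemma 10(c) then gives $\mu([x_0,b])\le2m$.

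Call a set of points *central* if the smallest interval $Z$ containing it and $x_0$ has $\mu(Z)\gg0$. A central set lies strictly between $a$ and $b$. By Lemma 10(c), the union of two central sets is central, and so is any interval $Y$ with $\mu(Y)\gg0$ that meets a central set.

Every central point $x$ has a *right flank*: a central interval $[x,x']$ with $\mu([x,x'])\ge R-O(1)$ such that $(x,x']$ contains every colour of $S$. To find it, move right from $x$ until all colours have appeared or $b$ is reached. The estimate follows from (5) and Lemma 10(a). Hence the interval is central, so $b$ was not reached. Left flanks are defined symmetrically.

Call a node $A$ *good* if $[A]$ is central and $\mu([A])\ll R$.

**Lemma 12.** *Let $Y\subseteq Y'\subseteq\Omega$ be intervals, with $Y$ central and $\mu(Y')\ll\mu(Y)\ll R$. There is a ladder of length tending to infinity whose nodes cover $Y$ but not $Y'$, and whose innermost node is good.*

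**Proof.** Lemma 10(b) gives such a ladder $B_1,\dots,B_t$ with $t\to\infty$, except that we must check that $B_t$ is good. The first $t-1$ nodes cover $[B_t]\cap\Omega$ but not $\Omega$. Hence $\mu([B_t]\cap\Omega)\ge t-2$, and this interval is central. It therefore avoids $a$ and $b$, so it equals $[B_t]$. Finally, $\mu([B_t])\le\mu(Y)\ll R$. ∎

In particular, a good node exists: take $Y'=\Omega$ and an interval $Y\subseteq\Omega$ containing $x_0$ with $\mu(Y)=\lfloor R/2\rfloor$.

**Lemma 13.** *We have $S=C$. If $A$ is good, then $hA$ and $dA$ exist and are good.*

**Proof.** *Step 1: nodes across the ends of $A$.* The right flank of $r(A)$ contains $A^+$. Let $[A^+,x]$ be the right flank of $A^+$. Then
$$\mu([r(A),x])\ge R-O(1). \tag{6}$$
Put $\theta=\lfloor(R+\mu([A]))/2\rfloor$, so that $\mu([A])\ll\theta\ll R$. By Lemma 10(a), some point $u$ with $\ell(A)<u<r(A)$ satisfies $\mu([u,x])=\theta$.

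Let $[u',u]$ be the left flank of $u$, and put $Y=[u',x]$. Then $Y$ is central and $\theta-2m\le\mu(Y)\le\theta$. In particular, $u'>\ell(A)$.

Apply Lemma 12 with $Y'=[\ell(A),x]$. Every node $Q$ of the resulting ladder, except possibly the outermost two, satisfies $A\to Q$. By (C), the ladder has colour $c(A)+\mathbf 1$. Let $Q$ now denote its innermost node, which is good.

We have obtained a good node of colour $c(A)+\mathbf 1$ from a good node of colour $c(A)$. Good nodes have colours in $S$, so repeating this $m$ times shows that $S=C$.

For each colour $c$, choose points $y_c\in[u',u)$ and $y'_c\in(A^+,x]$ of that colour. Both lie in $[Q]$. The mirror argument gives a node $P\to A$ of colour $c(A)+\mathbf 1$, and for each colour $c$ a point $z_c\in[P]\cap[A]$ of that colour.

*Step 2: existence.* Realize $A$, $P$, $Q$ and these $3m$ points. Let $J$ be $h\hat A$ or $d\hat A$, and let $c$ be its colour. By (G1) and (G2), $\hat Q\subset J$ and $\hat P\cap J=\emptyset$. Since $y'_c>A^+$ and $c\ne c(A)$, the real $\hat y'_c$ lies to the right of $\hat A$. So (G3) gives $y_cy'_c|z_c$, and this relation also holds in $G$.

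The lca $B$ of $y_c$ and $y'_c$ is therefore a node not containing $z_c$. We have
$$\ell(A)<z_c\le B^-<\ell(B)\le y_c<r(A)<A^+<y'_c\le r(B).$$
Thus $B$ is $hA$ or $dA$, according to the choice of $J$.

*Step 3: $B$ is good.* Lemma 10(c), together with (6) and $\mu([u,x])=\theta$, gives $\mu([u,A^+])\le\theta+2m$. Since $[B]\supseteq[u,A^+]$, we get $\mu([B])\ll R$.

Let $Z$ be the smallest interval containing $x_0$, $[A]$ and $A^+$. Then $\mu(Z)\gg0$. Suppose that $\mu(Z)-\mu(Z\cup[B])>3m$. Then there is a ladder $F_1,\dots,F_4$ covering $Z$ with $r(F_1)\le r(B)$. Hence $F_3\to B$ and $F_4\to B$, and (C) gives $c(F_4)=c(B)+\mathbf 1$.

Realize $A$, $B$ and $F_4$. By (G1) and (G2), $\hat F_4\subset\hat A$. But $A^+$ lies in $[F_4]$ and is realized outside $\hat A$, a contradiction. So $\mu(Z\cup[B])\ge\mu(Z)-3m\gg0$, and $[B]$ is central. ∎

## 6. Proof of Theorem 1

It remains to enforce $e$-alternation with a bounded number of forbidden graphs. Let $e\ge5$ and $L=e+N$. An *$e$-test* is a system with $2L+6$ elements of the following form.

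1. It has a chain of elements
$$\ell_1<\ell_2<r_1<\ell_3<r_2<\dots<\ell_L<r_{L-1}<r_L .$$
Both $\ell_s$ and $r_s$ have a blank colour $c_s$, and $c_{s+1}=c_s+(2,0)$.
2. For each blank colour there is a bit $\varepsilon$ such that two elements of that colour have $E=\varepsilon$ if their indices differ, and $E=1-\varepsilon$ if their indices agree.
3. For $s\in\{10,e+10\}$, there are three further elements $z_s,y_s\in(\ell_s,r_s)$ and $y'_s\in(\ell_{s+2},r_{s+2})$ with $y_sy'_s|z_s$. Their common colour has a tile as its symbol, and its tag minus that of $c_s$ lies in $\{3,\dots,7\}$.
4. These two tiles carry the same bit.

Let $\mathcal F_e$ consist of the underlying graphs of $G(X)$ for all $e$-tests $X$. The chain is determined by $c_1$ and nine bits. Each of the six further elements has boundedly many possible positions and colours, and these elements have $E$-bits only with each other. So **$\mathcal F_e$ is computable from $e$, and $|\mathcal F_e|$ is bounded independently of $e$.**

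**Lemma 14.** *If $X$ comes from a model with an $e$-alternating tiling, then $G(X)$ is $\mathcal F_e$-free.*

**Proof.** Suppose not. By Lemma 6, an $e$-test maps into $X$ so that colours, the bits $E$, and comparisons between different colours are preserved. Consecutive elements of the chain have different colours, so its order is preserved.

By condition 2, there is a smallest chord $I_s$ of colour $c_s$ containing $\ell_s$ and $r_s$, and it contains no other element of the chain of that colour. Note that $c_s=c_{s'}$ exactly when $s\equiv s'\pmod 9$.

Suppose $I_s$ is maximal under inclusion among $I_1,\dots,I_L$, with $s+9\le L$. Its right end lies between $r_s$ and $\ell_{s+9}$, and hence in some $I_{s'}$ with $s<s'\le s+8$. By maximality, $I_s\to I_{s'}$. Both chords are blank, so $I_{s'}=dI_s$, and the tags give $s'=s+1$. Any blank chord properly containing $dI_s$ contains the right end of $I_s$ and cannot cross $I_s$, so it properly contains $I_s$. Thus $I_{s+1}$ is also maximal.

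A maximal $I_t$ containing $I_1$ has $t\le9$, since otherwise it would contain $\ell_{t-9}$. Hence $I_{s+1}=dI_s$ for $9\le s\le L-9$.

Let $s\in\{10,e+10\}$. We have $z_s,y_s\in I_s$, while $y'_s\in d^2I_s$ lies to the right of $I_s$. Since $y_sy'_s|z_s$, some chord of their colour contains $y_s$ and $y'_s$ but not $z_s$. By (G1), this chord is $hI_s=hdI_{s-1}$, whose symbol is $\tau(I_{s-1})$. The two tiles in condition 4 are therefore $e$ rows apart, contradicting $e$-alternation. ∎

**Lemma 15.** *For every model, the graphs $G(X)$ with $X$ coming from that model have unbounded clique-width.*

**Proof.** Let $\Lambda_n$ be the crossing graph of the chords of level at most $n$ with centres in $[-1,1]$. Each level induces a path, and every two levels are joined by an edge. So $\Lambda_n$ has a $K_{n+1}$ minor. By (3) and (T4), the graphs $\Lambda_n$ have unbounded clique-width.

For each of these chords, place a pair of elements of its colour closely around each of its endpoints. Add further elements so that consecutive elements have different colours, and call the resulting system $X$. Its order is MSO-definable in the typed graph $G(X)$.

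Consider a pair around a left endpoint and a later pair of the same colour around a right endpoint. If all pairs are close enough, the sum in (G5) is odd exactly when the two endpoints belong to the same chord. So, after marking the four roles of the elements, a fixed MSO transduction produces $\Lambda_n$ from $G(X)$. Now apply (T2). ∎

**Lemma 16.** *If the $(\mathcal F_0\cup\mathcal F_e)$-free graphs have unbounded clique-width, there is an $e$-alternating quarter tiling.*

**Proof.** By Lemmas 7 and 11, Section 5 applies. Fix a good node $A$. By Lemma 13, applying any fixed word in $h$ and $d$ to $A$ gives a good node.

Define the *tile* of a good node $B$ to be the symbol of $hdB$. Realizing the boundedly many nodes involved shows that $dhB=h^8dB$, and that the tiles of good nodes satisfy (4). Let $\tau(n,j)$ be the tile of $h^jd^{n+9}A$. After passing to a diagonal subsequence, each of these tiles is eventually constant. Their limits form a quarter tiling.

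Suppose $\beta_n=\beta_{n+e}$ for some $n$. Put $A_s=d^{n+s}A$ for $0\le s\le L$, and let $\ell_s=\ell(A_s)$ and $r_s=r(A_s)$ for $s\ge1$. We check the conditions for an $e$-test.

*Condition 1.* The colours are correct by realization. The order follows from $A_s\to A_{s+1}$ and from (G2), which gives $r_s<\ell_{s+2}$.

*Condition 2.* Realize $A_{s-1},\dots,A_{s+9}$ together with the parents of $A_s$ and $A_{s+9}$, omitting a parent if it is a root. By (G4), each parent properly contains both nodes, so the parents coincide. Thus all the $A_s$ of one colour with $s\ge1$ are siblings. The lca $A'$ of $\ell_s$ and $r_s$ contains the same points as $A_s$. Hence $A_{s-1}\to A'$, and $A'=A_s$ by the uniqueness of $dA_{s-1}$. Condition 2 follows because bits alternate in a cotree.

*Conditions 3 and 4.* For $s\in\{10,e+10\}$, put $B=hA_s$, $z_s=B^-$ and $y_s=\ell(B)$. By (5), the interval $[A_{s+2}]$ contains a point $y'_s$ of colour $c(B)$. Realization, (G2) and (G3) give $y_sy'_s|z_s$. The two symbols are $\tau(n,0)$ and $\tau(n+e,0)$, which carry the same bit.

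The threads of these points induce a member of $\mathcal F_e$, a contradiction. ∎

**Proof of Theorem 1 and Corollary 2.** Given $k\ge2$, compute a prime $e$ with $2^k\le e<2^{k+1}$. Lemmas 4, 7 and 14–16 show that
$$\text{the }(\mathcal F_0\cup\mathcal F_e)\text{-free graphs have bounded clique-width}\iff T_k\text{ is mortal}.$$
Take $p=|\mathcal F_0|+\max_e|\mathcal F_e|$, repeating graphs if necessary. Hardness follows from (T1).

For membership in $\Sigma_1$, we show that, given $w$ and a finite set $\mathcal F$, one can decide whether all $\mathcal F$-free graphs have rank-width at most $w$. A minimal counterexample has rank-width $w+1$, so its clique-width is less than $2^{w+2}$. Having rank-width at most $w$ is effectively expressible in MSO with parity predicates [6, 17]. Satisfiability of such sentences on graphs of clique-width at most a given number is decidable [5]. This gives the decision procedure.

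Trying $w=1,2,\dots$ now semidecides boundedness. A computable bound as in Corollary 2 would reduce this search to a single value of $w$, and would make the problem decidable. ∎

## 7. Proof of Theorem 3

Following [11], an *$(a,b)$-pattern* is a graph on $[a]\times[b]$, with $a$ *rows* and $b$ *layers*, that satisfies three conditions.

- Each layer is a clique or an independent set.
- Non-consecutive layers are *homogeneous*, that is, complete or anticomplete to each other.
- Between two consecutive layers, the vertices in rows $i$ and $i'$ are adjacent exactly when $i\sim i'$, for some relation $\sim$ among $=,\ne,\le,\ge,<,>$.

A class is *pattern-free* if, for some $a$ and $b$, none of its members contains an induced $(a,b)$-pattern. Cographs are pattern-free, since they are 2-well-quasi-ordered [11].

The honest graphs form a hereditary class, of unbounded clique-width by Lemma 15. Suppose that, for some $b$, they contain $(a,b)$-patterns with $a$ arbitrarily large. It suffices to bound $b$ by an absolute constant.

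Give each vertex the real position of its thread. By Ramsey's theorem, we may keep many rows so that each layer has one type, and so that the comparison between the positions of $(i,j)$ and $(i',j')$ depends only on $j$, $j'$ and the sign of $i-i'$. Each layer is then monotone. Two layers either have disjoint convex hulls or are interleaved row by row. Interleaving is an equivalence relation, and we call its classes *bundles*. Different bundles have disjoint convex hulls.

Consecutive layers are not homogeneous. So if they lie in different bundles, they have the same type $K_c$. In that case call the two bundles *linked*. For each of the six relations $\sim$, rows $i,i+1$ together with either columns $i,i+1$ or columns $i+1,i+2$ give a $2\times2$ submatrix with odd sum. By (G5), there is then a chord with one end between rows $i$ and $i+1$ of the first layer and the other end in the hull of the second layer.

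Suppose a bundle $X$ is linked to two different bundles $Y$ and $Z$. Consider the chords just found for $1\le i\le4$ (early) and $6\le i\le9$ (late). Either all early chords to $Y$ cross all late chords to $Z$, or all early chords to $Z$ cross all late chords to $Y$. This contradicts (3). Since the layers form a path, there are at most two bundles.

An $O$-layer is matched by thread edges to at most one other layer. So, unless it is the first or last layer, it is consecutive with an $O$-layer of another colour in its own bundle. Conversely, any two $O$-layers of different colours in one bundle are not homogeneous, so they are consecutive. It follows that each bundle has at most three $O$-layers, and there are at most six in total.

A run of marker layers follows the threads without turning back. It has length at most $\rho$ and cannot join two $K$-layers. A run of $K$-layers is a pattern in a cograph, so it has bounded length. Deleting the $O$-layers therefore leaves at most seven segments, each of bounded length. Hence $b$ is bounded. ∎
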